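\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\sS}{\mathsf S}
\newcommand{\br}{\mathbf r}
\newcommand{\be}{\mathbf e}
\newcommand{\bn}{\mathbf n}
\newcommand{\vs}{\varsigma}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}}

\title{Inevitable Shock Formation near Arbitrary Monotone Shear Flows\\ for 2D Compressible Euler Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the nonlinear isentropic Euler equations on $\mathbb T\times\mathbb R$ near an arbitrary uniformly monotone shear flow, at any Mach number. Every smooth, compactly supported perturbation that depends on $x$, multiplied by a small amplitude $\epsilon$, breaks down within time $O(\epsilon^{-2/5})$. No spectral or smallness condition is imposed on the profile. A shock forms in the outgoing sound wave, at a time given asymptotically by a linear radiation field. If the shear rate varies slowly, the lifespan is exactly of order $\epsilon^{-2/5}$. If instead the flow has an unstable mode, there are perturbations of size $\epsilon$ that break down in time $O(\log(1/\epsilon))$. The main tool is a nonlocal energy near the sound front, which grows only polynomially for every profile and remains valid as the gradient blows up.
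\end{abstract}

\section{Introduction}

Consider an inviscid isentropic gas on the cylinder $\mathbb T\times\mathbb R$,
\begin{equation}\label{Euler}
\partial_t\rho+\nabla\cdot(\rho u)=0,\qquad \partial_t(\rho u)+\nabla\cdot(\rho u\otimes u)+M^{-2}\nabla p(\rho)=0.
\end{equation}
The pressure is smooth, with $p'>0$ and $p'(1)=1$. We assume that $\Gamma:=1+\frac12p''(1)\ne0$, as is the case for all polytropic gases. Each shear flow $\rho=1$, $u=(U(y),0)$ is a steady solution. The substitution $(t,u)\mapsto(t/M,Mu)$ replaces $M$ by $1$ and $U$ by $MU$, so we take $M=1$ without loss of generality.

For an incompressible fluid, small perturbations of a spectrally stable monotone shear are mixed and their velocity is damped. This was proved for the linearized equations by Zillinger \cite{Z} and Wei--Zhang--Zhao \cite{WZZ}. The nonlinear results, in Gevrey classes, are due to Bedrossian--Masmoudi \cite{BM}, Ionescu--Jia \cite{IJ} and Masmoudi--Zhao \cite{MZ}.

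In a gas, the shear also amplifies sound. Antonelli--Dolce--Marcati \cite{ADM} showed that linear perturbations of the Couette flow grow like $t^{1/2}$, although their solenoidal part decays. Li--Zhang--Zhao \cite{LZZ} obtained the same upper bounds for monotone flows with slowly varying shear rate. Rapidly varying profiles can have exponentially growing modes; see \cite{Bl,WWWZ} for compressible shear layers. These results are linear. With viscosity, nonlinear stability is known near the Couette flow; see \cite{LWXZ} and its references. Without viscosity one expects the growing sound wave to break. In the theory of accretion discs, Goodman--Rafikov \cite{GR} formally derived a Burgers equation for density waves in a uniform shear, and predicted a shock at a distance proportional to the power $-2/5$ of the amplitude; see also \cite{HP}.

The rigorous theory of multidimensional breakdown goes back to Sideris \cite{Si}. For small solutions of quasilinear wave equations, John \cite{J} and H\"ormander \cite{H1} bounded the lifespan from below in terms of the radiation field, and Alinhac \cite{A2} proved blowup at that time under a nondegeneracy condition. Shock formation from compressive data was established by Christodoulou--Miao \cite{CM} and, with vorticity, by Luk--Speck \cite{LS}, Buckmaster--Shkoller--Vicol \cite{BSV} and Shkoller--Vicol \cite{SV}. Recently Klainerman--Wang--Yang--Yu \cite{KWYY} proved that all small, compactly supported, irrotational perturbations of a constant state in three dimensions form shocks.

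These works do not apply to small perturbations of a shear flow. There the vorticity is of order one, the energy inequality allows exponential growth, and for a general profile such growth does occur. This leads to the question addressed here: what happens to a small perturbation of a general monotone shear flow under the nonlinear evolution, and how does the answer depend on linear stability?

\subsection{Main results}

Throughout the paper, $U$ is smooth and
\begin{equation}\label{U}
0<U'_{\inf}\le U'\le U'_{\sup}<\infty,\qquad U^{(j)}\in L^\infty\quad\text{for all }j\ge2.
\end{equation}
We write $v=u-(U,0)$ and take data
\begin{equation}\label{data}
(\rho-1,v)|_{t=0}=\epsilon(\rho_{in},v_{in}),\qquad (\rho_{in},v_{in})\in C_c^\infty(\{|y|<R\}).
\end{equation}
Let $T_\epsilon$ be the lifespan of the smooth solution.

Define $y_1$ by $U(y_1)=2$, and for $y\ge y_1$ set $\beta=\sqrt{U^2-1}$ and $\theta=x-\int_{y_1}^y\beta$. Consider the linearized solution with data $(\rho_{in},v_{in})$. We shall see that its density, minus its $x$-average, equals
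\[
U(y)^{1/2}f_+(y-t,\theta)+O(t^{-1/2})
\]
as $t\to\infty$ with $y-t$ bounded below. The \emph{radiation field} $f_+(z,\theta)$ is smooth and has mean zero in $\theta$. The reflection $(x,y,u)\mapsto(-x,-y,-u)$ preserves \eqref{Euler} and \eqref{U}, and defines a second field $f_-$. For $A\ge0$ put
\[
\mathfrak g_\pm(A)=\max_{z\ge-A,\ \theta\in\mathbb T}\Gamma\,\partial_\theta f_\pm(z,\theta),\qquad I_\pm(t)=\int_0^t|U(\pm t')|^{3/2}dt'.
\]
Then $\mathfrak g_\pm(A)>0$ unless $f_\pm$ vanishes for $z\ge-A$, and $I_\pm(t)\approx t^{5/2}$ for large $t$.

\begin{theorem}\label{thm1}
Assume \eqref{U}, and suppose that $(\rho_{in},v_{in})$ is not independent of $x$.

\emph{(i)} The fields $f_+$ and $f_-$ do not both vanish identically.

\emph{(ii)} Let $\mathfrak g_\pm(A)>0$. For small $\epsilon$ there is a time $t^\sharp$, with
\[
\lim_{\epsilon\to0}\epsilon I_\pm(t^\sharp)=1/\mathfrak g_\pm(A),
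\]
such that the solution exists and is smooth for $t<t^\sharp$ in the wave zone $\Omega=\{\pm y\ge(1+\epsilon^{3/5})t-A\}$. It forms a shock there, in the sense that
\[
|\rho-1|+|v|\lesssim\epsilon^{4/5}\ \text{ in }\Omega,\qquad \sup_{\Omega\cap\{t=t'\}}|\nabla\rho|\approx\frac1{t^\sharp-t'}\ \text{ as }t'\uparrow t^\sharp.
\]

\emph{(iii)} In the situation of \emph{(ii)}, $T_\epsilon\le t^\sharp$. In particular, $T_\epsilon\lesssim\epsilon^{-2/5}$.
\end{theorem}

For the profiles studied in \cite{LZZ}, this is the true order of the lifespan.

\begin{theorem}\label{thm2}
There are an integer $n$ and $\delta_0=\delta_0(U'_{\inf},U'_{\sup})>0$ with the following property. If \eqref{U} holds and $\|U''\|_{W^{n,\infty}}\le\delta_0$, then for all data \eqref{data} there is $c_0>0$ such that, for small $\epsilon$, $T_\epsilon>c_0\epsilon^{-2/5}$ and
\[
\|(\rho-1,v)(t)\|_{L^2\cap L^\infty}\lesssim\epsilon\langle t\rangle^{1/2},\qquad 0\le t\le c_0\epsilon^{-2/5}.
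\]
Hence $T_\epsilon\approx\epsilon^{-2/5}$ whenever the data depend on $x$.
\end{theorem}

An \emph{unstable mode} is a nonzero $L^2$ solution $e^{\zeta t+ikx}\widehat W(y)$ of the linearized equations with $\re\zeta>0$. Its growth rate $\re\zeta$ is at most $U'_{\sup}/2$, by the energy identity.

\begin{theorem}\label{thm3}
Assume \eqref{U} and that unstable modes exist. Let $\sigma$ be the growth rate of one of them, larger than half the supremum of all growth rates. For each small $\epsilon$ there is a perturbation in $C_c^\infty$, of size at most $C_n\epsilon$ in every $H^n$, that forms a shock in a domain of determinacy and has lifespan at most
\[
\sigma^{-1}\log(1/\epsilon)+C.
\]
\end{theorem}

\begin{remark}
The logarithmic order is optimal, since the standard $H^3$ estimate gives a lifespan $\gtrsim\log(1/\epsilon)$ for all perturbations of size $\epsilon$. Unstable profiles satisfying \eqref{U} exist; see Remark \ref{rem example}. In Theorem \ref{thm1} some dependence on $x$ is needed, because a perturbation by another shear flow is steady.
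\end{remark}

\begin{remark}
The shock time in each wave zone is determined asymptotically, with no nondegeneracy condition on $f_\pm$. On the whole cylinder we determine only the order of $T_\epsilon$, and only for the profiles of Theorem \ref{thm2}. We do not prove that the shock in the wave zone is the first singularity.
\end{remark}

\subsection{Strategy of the proof}

The shear refracts sound towards the vertical. At height $y\approx t$ the wave has amplitude $\epsilon t^{1/2}$ and frequency of order $t$. It therefore steepens at the rate $\epsilon t^{3/2}$ and breaks at times of order $T=\epsilon^{-2/5}$.

\subsubsection{A polynomial energy estimate for every profile}
The wave zone is causally closed, so it can be studied with the weight $e^{\lambda(y-t)}$, in the spirit of \cite{A3}. For large $\lambda$ this weight damps all unstable modes. It does not damp nearly vertical sound, for which the energy inequality still allows exponential growth. We correct this with a normal form, a compensating term as in \cite{SK}, and a multiplier that turns energy into wave action. The multiplier depends on the time $L$ remaining before the shock, which was suggested by the terminal-time weights of \cite{LZZ}. It defines an interpolation norm, so only Lipschitz bounds on the coefficients are needed. The resulting growth rate is $C/L$.

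\subsubsection{Reaching the shock}
We expand the solution in powers of $\epsilon$ in Alinhac's blowup coordinates \cite{A2}. There the series is asymptotic up to and beyond the shock time. The energy estimate shows that it describes the true solution until a time $1/T$ before the shock. We cross the last interval with the exact eikonal function and the good unknown of \cite{A1}. As in \cite{CM}, the top-order energy may blow up, but at a rate independent of the number of derivatives. Lower orders are then recovered by integration in time.

For Theorem \ref{thm3}, the same argument is applied to Grenier's expansion \cite{G} of the solution leaving an unstable mode.

\subsubsection{The lower bound}
Theorem \ref{thm2} needs an estimate without loss on the whole cylinder. We use the modified vorticity of \cite{LZZ} and a bounded dissipative weight of the type used in \cite{Z,LZZ}. The new points are a commutator bound at frequency $T$, a nonlinear correction of the vorticity, and the use of $\partial_t$ to obtain sharp pointwise bounds.

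\subsection{Outline of the paper}
Section \ref{sec2} contains preliminaries, and Section \ref{sec3} the weighted energy estimate. The radiation field is studied in Section \ref{sec4}, and shock formation in Section \ref{sec5}. Section \ref{sec6} gives the global estimate for slowly varying shear. The theorems are proved in Section \ref{sec7}.

\subsection{Notations}
\begin{itemize}
\item $\|\cdot\|$ is the $L^2$ norm and $\langle\cdot,\cdot\rangle$ is the real part of the inner product. Also $\langle\xi\rangle=\sqrt{1+\xi^2}$.
\item $(k,\eta)$ is dual to $(x,y)$, and multipliers are identified with their symbols. The $k$-th Fourier mode of $g$ is $g_k$, its $x$-average is $\bar g$, and $g_{\ne}=g-\bar g$. For vectors, the subscripts $0,1,2$ denote components.
\item $z=y-t$, $D=\partial_t+U\partial_x$, $\br=(1,0,1)$ and $\be=(0,1,0)$.
\item Implicit constants may depend on $U$, $p$, $A$ and the data, but not on $\epsilon$, $t$ or $T$.
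\end{itemize}

\section{Preliminaries}\label{sec2}

Let $c=\sqrt{p'(\rho)}$ and $s=\int_1^\rho c(\rho')\,d\rho'/\rho'$, so that $c=1+(\Gamma-1)s+O(s^2)$. Put $W=(s,v_1,v_2)$ and
\[
\sS(\xi)=\begin{pmatrix}0&\xi^{T}\\ \xi&0\end{pmatrix},\qquad A_j(W)=v_jI+c\,\sS(e_j),\qquad a_j(W)=A_j(W)-\sS(e_j).
\]
Then \eqref{Euler} becomes
\begin{equation}\label{sym}
\cL W+a_j(W)\partial_jW=0,\qquad \cL W=DW+\sS(\nabla)W+U'v_2\be.
\end{equation}
With $w_\pm=(s\pm v_2)/2$ and $F_\pm=(F_0\pm F_2)/2$, the equation $\cL W=F$ reads
\begin{equation}\label{char}
(D\pm\partial_y)w_\pm+\tfrac12\partial_xv_1=F_\pm,\qquad Dv_1+U'v_2+\partial_xs=F_1.
\end{equation}

We use the classical theory of symmetric hyperbolic systems \cite{Ma}. The term $U\partial_x$ is harmless, since it is skew and its commutators with derivatives have bounded coefficients. Signals travel in $y$ with speed at most $1+C|W|$. A \emph{domain of determinacy} is a region bounded by planes $y=y_0+\mathsf vt$ through which no signal enters. In such a region smooth solutions exist locally and are unique. They continue as long as $W$ is small and $\nabla W$ is bounded.

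Next fix $k$ and let $\Lambda=(\ell^2+\eta^2)^{1/2}$ with $\ell\ge1$. A \emph{weight} is a constant times a product of fixed powers of $\Lambda$ and of $1+L^2k^2\Lambda^{-2}$. A multiplier $b(\eta)$ has order $\varpi$ if $|\partial_\eta^jb|\lesssim\varpi\Lambda^{-j}$ for all $j$. An operator $\mathcal R$ is $O(\varpi)$ if $\varpi_1^{-1}\mathcal R\varpi_2^{-1}$ is bounded on $L^2$ for the factorizations $\varpi=\varpi_1\varpi_2$ in use. The composition formula and the Calder\'on--Vaillancourt theorem give, for a function $\phi(y)$ and a fixed integer $n$,
\begin{equation}\label{calc}
\begin{gathered}
\phi b=O(\varpi\|\phi\|_{C^n}),\qquad [b,\phi]=O(\varpi\Lambda^{-1}\|\phi'\|_{C^n}),\\
[b,\phi]+i\phi'\partial_\eta b=O(\varpi\Lambda^{-2}\|\phi''\|_{C^n}),
\end{gathered}
\end{equation}
uniformly in $k,\ell,L$. See \cite[\S\S18.5--18.6]{H2} or \cite[\S\S2, 4]{LZZ}. We often use $|k|\Lambda^{-2}\le k^2\Lambda^{-2}$.

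For the rest of this section and in Section \ref{sec3}, let $\lambda\ge1$, $L>0$ and
\[
\Lambda=(\lambda^2+k^2+\eta^2)^{1/2},\qquad m=(1+L^2k^2\Lambda^{-2})^{1/4},\qquad\text{so that }1\le m\le\langle L\rangle^{1/2}.
\]

\begin{lemma}\label{lem interp}
Let $a_1,a_2$ be bounded, smooth, real symmetric matrices with $|\nabla a|+L|\partial_xa|\le\varkappa$. Then $|\langle m\partial_j(a_jg),mg\rangle|\le C\varkappa\|mg\|^2$.
\end{lemma}

\begin{proof}
Let $\mathcal Kg=\partial_j(a_jg)$. The group $e^{\tau\mathcal K}$ has norm at most $e^{C\varkappa|\tau|}$ on $L^2$. The adjoint group, generated by $-a_j\partial_j$, satisfies the same bound in the norm $\|\Lambda\cdot\|$. By duality, $|\langle\Lambda^{-1}\mathcal Kg,\Lambda^{-1}g\rangle|\le C\varkappa\|\Lambda^{-1}g\|^2$. Moreover,
\[
\|m^2g\|^2=\|g\|^2+L^2\|\Lambda^{-1}\partial_xg\|^2,\qquad L\|\Lambda^{-1}[\partial_x,\mathcal K]g\|\le C\varkappa\|g\|.
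\]
So the group satisfies the same bound in the norm $\|m^2\cdot\|$. By complex interpolation it does so in the norm $\|m\cdot\|$. Differentiating at $\tau=0$ proves the lemma.
\end{proof}

\section{The weighted energy estimate}\label{sec3}

Let $\cL_\lambda=e^{\lambda z}\cL e^{-\lambda z}=\cL+\lambda(I-\sS(e_2))$.

\begin{proposition}\label{prop energy}
Assume \eqref{U}. There is $\lambda_0$ such that the following holds for $\lambda\ge\lambda_0$. Let $L=L(t)>0$ with $|L'|\le1$, and let
\[
\cL_\lambda V+\partial_j(a_jV)+\mathcal BV=F,
\]
where the $a_j$ are real symmetric and
\begin{equation}\label{coef}
|\nabla a|+L|\partial_xa|+|\mathcal B|\le\frac{C_0}L,\qquad |a|+|\br\cdot\mathcal B\br|+|\br\cdot\mathcal B\be|\le\frac{C_0}{L\langle L\rangle^{1/2}}.
\end{equation}
Then there is an energy $\mathcal E\approx\|mV\|^2$ with
\[
\frac d{dt}\mathcal E\le\frac CL\mathcal E+C\|mF\|\mathcal E^{1/2},\qquad C=C(U,\lambda,C_0).
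\]
\end{proposition}

\begin{proof}
In Steps 1--3 we take $a_j=\mathcal B=0$ and fix $k$. The constants there do not depend on $\lambda$. Put $\vs=|k|/\Lambda$ and $\mathsf h=U'k\eta\Lambda^{-2}$.

\step{Step 1. A normal form for the shear term.}
Let $\ell=(\lambda^2+k^2)^{1/2}$, $P=(\partial_y-\ell)^{-1}$, and
\[
\widetilde V=V-(U'PV_0)\be,\qquad\widetilde F=F-(U'PF_0)\be.
\]
We have $(D+\lambda)V_0=F_0-\partial_xV_1-(\partial_y-\lambda)V_2$ and $P(\partial_y-\lambda)-1=(\ell-\lambda)P=O(\vs)$. Hence the term $U'V_2$ cancels from the second equation, and
\begin{align*}
(D+\lambda)\widetilde V_0+\partial_x\widetilde V_1+(\partial_y-\lambda)\widetilde V_2+U'\partial_xP\widetilde V_0&=\widetilde F_0,\\
(D+\lambda)\widetilde V_1+\partial_x\widetilde V_0&=\widetilde F_1+O(\vs)\widetilde V,\\
(D+\lambda)\widetilde V_2+(\partial_y-\lambda)\widetilde V_0&=\widetilde F_2.
\end{align*}

\step{Step 2. The multiplier.}
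Let $g=m\widetilde V$. For large $\lambda$ we have $\|g\|\approx\|mV\|$ and $\|\Lambda(g-mV)\|\lesssim\|g\|$. Since
\[
-k\partial_\eta\log m=\frac{k\eta}{2\Lambda^2}-\frac{k\eta}{2(\Lambda^2+L^2k^2)},\qquad|\partial_t\log m|\le\frac1{2L},
\]
\eqref{calc} gives
\begin{equation}\label{Dm}
[D,m]m^{-1}=\tfrac12\mathsf h+O(L^{-1})+O(\vs^2).
\end{equation}
The symbol of $\partial_xP$ is $(k\eta-ik\ell)\Lambda^{-2}$, and its imaginary part contributes only a commutator. Thus
\[
\langle mU'\partial_xPm^{-1}g_0,g_0\rangle=\langle\mathsf hg_0,g_0\rangle+O(\|\vs g\|^2).
\]
Set $\mathsf d^2=\|g_1\|^2+\|g_0-g_2\|^2$. The leading terms cancel on vertical sound waves:
\[
|\tfrac12\langle\mathsf hg,g\rangle-\langle\mathsf hg_0,g_0\rangle|\lesssim\|\vs g\|\,\mathsf d.
\]
Using $\|\vs g\|\lesssim\|\vs g_0\|+\mathsf d$, we obtain
\[
\frac12\frac d{dt}\|g\|^2+\lambda\mathsf d^2\le C(\mathsf d^2+\|\vs g_0\|^2)+\frac CL\|g\|^2+\langle m\widetilde F,g\rangle.
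\]

\step{Step 3. A compensating term.}
Let $\mathcal C=\langle\partial_x\Lambda^{-2}g_0,g_1\rangle$, so that $|\mathcal C|\le\lambda^{-1}\|g\|^2$. In $d\mathcal C/dt$, the term $\partial_xg_0$ from the second equation gives $-\|\vs g_0\|^2$. Since $\lambda\le\Lambda$, the other homogeneous terms are bounded by
\[
C\|\vs g\|\mathsf d+C\lambda^{-1}\|\vs g\|^2+CL^{-1}\|g\|^2.
\]
Put $\mathcal E=\frac12\|g\|^2+K_1\mathcal C$ and $\mathsf D^2=\mathsf d^2+\|\vs g\|^2$. Choose first $K_1$ and then $\lambda_0$ large. After summing over $k$,
\begin{equation}\label{basic}
\frac d{dt}\mathcal E+\mathsf D^2\le\frac CL\|g\|^2+\langle mF,g\rangle+C\|\Lambda^{-1}mF\|\,\mathsf D.
\end{equation}

\step{Step 4. The variable coefficients.}
We apply \eqref{basic} with $F$ replaced by $F-F^1-F^2$, where $F^1=\partial_j(a_jV)$ and $F^2=\mathcal BV$. Note that $\mathsf D\lesssim\|g\|$.

By \eqref{coef}, $\|\Lambda^{-1}mF^1\|\lesssim L^{-1}\|g\|$. Together with Lemma \ref{lem interp} and $\|\Lambda(g-mV)\|\lesssim\|g\|$, this bounds the contribution of $F^1$ by $CL^{-1}\|g\|^2$.

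For $F^2$ we have
\[
\|mF^2\|\lesssim\langle L\rangle^{1/2}L^{-1}\|g\|,\qquad|\br\cdot F^2|\lesssim L^{-1}|V_0-V_2|+L^{-1}\langle L\rangle^{-1/2}|V|.
\]
Both $V_0-V_2$ and the part of $g$ orthogonal to $\br$ have norm $\lesssim\mathsf D$. So $F^2$ contributes at most
\[
C\langle L\rangle^{1/2}L^{-1}\|g\|\mathsf D+CL^{-1}\|g\|^2.
\]
This is bounded by $\mathsf D^2+CL^{-1}\|g\|^2$, by Young's inequality if $L\ge1$ and by $\mathsf D\lesssim\|g\|$ if $L\le1$.
\end{proof}

\section{Linear waves and the radiation field}\label{sec4}

\subsection{Asymptotics in the wave zone}

Fix $A\ge0$. Let $t_1=2A+C$, with $C$ so large that $U\ge2$ and $U\gtrsim t$ in
\[
\mathcal Z=\{t\ge t_1,\ z\ge-A-1\}.
\]
We use the coordinates $(t,y,\theta)$ in $\mathcal Z$. Given $\sigma>0$, we write $g=\cO_\sigma(t^q)$ if every derivative of $g$ is $O(t^qe^{-\lambda z})$ for every $\lambda\in(0,\sigma)$. This notation absorbs powers of $\langle z\rangle$. We call $g$ \emph{$\sigma$-tempered} if the same holds with $q$ allowed to depend on the number of $y$-derivatives, but not on the number of other derivatives.

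A formal power series solution $\sum_{j\ge1}\epsilon^jW_j$ of \eqref{sym} is \emph{tempered} if, for some $\sigma>0$, each $W_j$ is $j\sigma$-tempered.

\begin{lemma}\label{lem tempered}
The formal solution with the data \eqref{data} is tempered.
\end{lemma}

\begin{proof}
Each $W_j$ is supported in $|y|\le t+R$, and $\cL W_j$ is a polynomial in the preceding terms and their gradients. For large $\lambda$, Proposition \ref{prop energy} with constant $L$ shows that a solution of $\cL W=F$ satisfies
\[
\|e^{\lambda z}W(t)\|\lesssim\langle t\rangle^{1/2}\Big(\|e^{\lambda y}W(0)\|+\int_0^t\|e^{\lambda z}F\|\,dt'\Big).
\]
The derivatives $\partial_t$ and $\partial_x$ commute with $\cL$, while $[\partial_y,\cL]W=U'\partial_xW+U''v_2\be$. By induction on $j$ and $i$ and Sobolev embedding,
\[
|\partial_y^i\partial_t^a\partial_x^bW_j|\lesssim\langle t\rangle^{q(i,j)}e^{-\lambda z}
\]
on the whole cylinder, for all $a,b$ and all large $\lambda$.
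\end{proof}

Define $\bn(\mathsf p)=(-1,\mathsf p)/\langle\mathsf p\rangle$ and $r(\mathsf p)=(1,\bn(\mathsf p))$. Let $\bn_0=\bn(\beta)$ and $r_0=r(\beta)$, so that $r_0=\br+O(1/U)$. In the coordinates $(t,y,\theta)$,
\begin{equation}\label{Ltheta}
\cL W=G^0W+U(I-\sS(\bn_0))W_\theta,\qquad G^0W=W_t+\sS(e_2)W_y+U'v_2\be.
\end{equation}
The matrix $I-\sS(\bn_0)$ has eigenvalues $0,1,2$, and its kernel is spanned by $r_0$.

\begin{lemma}\label{lem linear}
Let $W$ be $\sigma$-tempered and $\cL W=F$ in $\mathcal Z$. Write $\cO=\cO_\sigma$, and suppose that $q_1,q_2>\frac12$ and
\[
F_{\ne}=\cO(t^{q_1+1}),\quad r_0\cdot F_{\ne}=\cO(t^{q_1-1}),\qquad\bar F=\cO(t^{q_2}),\quad r_0\cdot\bar F=\cO(t^{q_2-1}).
\]
Then $W_{\ne}=\cO(t^{q_1})$ and $\bar W=\cO(t^{q_2})$. If $F=0$, then $\bar W=\cO(1)$ and
\[
W_{\ne}=U^{1/2}f(z,\theta)\br+\cO(t^{-1/2})
\]
for some $f=\cO(1)$. If in addition the mode $f_k$ vanishes, $k\neq0$, then $W_k=\cO(t^{-q})$ for every $q$.
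\end{lemma}

\begin{proof}
Along the characteristics of $w_-$ and $v_1$ in \eqref{char}, $z$ decreases at the rates $2$ and $1$. So integrating a source $O(t^qe^{-\lambda z})$, $q\ge0$, along them gives the same bound.

\step{Step 1. One exponent for all derivatives.}
Choose $q\ge0$ with $F=\cO(t^q)$ such that all $(t,\theta)$-derivatives of $W$ have exponent $q$. We show by induction on $i$ that the same holds for $\partial_y^iW$. By temperedness it holds with some exponent $q'\geq q$.

Apply $\partial_y^i$ to \eqref{char}. The commutators have bounded coefficients and contain fewer $y$-derivatives. In the present coordinates $D+\partial_y$ becomes $\partial_t+\partial_y+(U-\beta)\partial_\theta$, so the equation for $w_+$ gives $\partial_y^iw_+$ the exponent $q$. The equation for $v_1$, solved for $U\partial_\theta v_1$, gives $\partial_y^i\partial_\theta v_1$ the exponent $\max(q,q'-1)$. Integrating the equation for $w_-$, and then that for $v_1$, gives the same exponent for $\partial_y^iw_-$ and $\partial_y^iv_1$. Finitely many repetitions reduce $q'$ to $q$. Hence $W=\cO(t^q)$.

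\step{Step 2. The mean.}
We have $\bar F_+=\frac12r_0\cdot\bar F+O(1/U)\bar F=\cO(t^{q_2-1})$. Integrating the averaged equations \eqref{char} for $\bar w_+$, $\bar w_-$ and $\bar v_1$, in this order, gives the claims about $\bar W$.

\step{Step 3. The nonzero modes.}
Write $W_{\ne}=wr_0+W^\perp$ with $r_0\cdot W^\perp=0$, and suppose that $W_{\ne}=\cO(t^q)$. Solving \eqref{Ltheta} for $W^\perp_\theta$ gives $W^\perp=\cO(t^{q-1}+t^{q_1})$. Next take the product of \eqref{Ltheta} with $r_0/2$. We have
\[
\tfrac12r_0\cdot G^0(wr_0)=w_t+\frac\beta U\Big(w_y-\frac{U'}{2U}w\Big)+O(U^{-3})w.
\]
Also $\sS(e_2)r_0=r_0+O(1/U)$ and $r_0\cdot\be=-1/U$, so $r_0\cdot G^0W^\perp$ gains a factor $1/U$. Therefore
\begin{equation}\label{transport}
(\partial_t+\partial_y)(U^{-1/2}w)=\cO(t^{q-5/2}+t^{q_1-3/2}).
\end{equation}
Thus $q$ may be replaced by $\max(q_1,q-\frac12)$, and iteration gives $W_{\ne}=\cO(t^{q_1})$.

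If $F=0$, the terms with $q_1$ are absent and the iteration reaches $q=\frac12$. Then \eqref{transport} gives $U^{-1/2}w=f(z,\theta)+\cO(t^{-1})$. If $f_k=0$, we integrate \eqref{transport} for that mode from $t=\infty$. Each repetition then gains one power of $t$.
\end{proof}

Applied to $W_1$, for every $A$, the lemma defines the radiation field $f_+$ of a tempered formal solution.

\subsection{Nonvanishing of the radiation field}

Let $d=\zeta+ikU(y)$. The equation $\cL(e^{\zeta t+ikx}\widehat W)=e^{\zeta t+ikx}g(y)$ is equivalent to $d\hat v_1=g_1-U'\hat v_2-ik\hat s$ together with
\begin{equation}\label{ODE}
\hat s'=-d\hat v_2+g_2,\qquad\Big(\frac{\hat v_2}d\Big)'=-\Big(1+\frac{k^2}{d^2}\Big)\hat s+\frac{g_0}d-\frac{ikg_1}{d^2}.
\end{equation}
In terms of $\hat w=(\hat w_+,\hat w_-)$, this has the form
\begin{equation}\label{ODEw}
\hat w_\pm'=\mp d\,\hat w_\pm+O(k^2/|d|)\,\hat w+O(1+|k|/|d|)\,g.
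\end{equation}
Suppose that $k\ne0$, $\re\zeta>0$, and $g=0$ on $[R,\infty)$. Then $|d|\ge U'_{\inf}\,y/2$ for large $y$. By Gronwall's inequality, either $\widehat W=0$ on $[R,\infty)$ or
\begin{equation}\label{lower}
|e^{\zeta y}\hat w(y)|\gtrsim y^{-C_k}\quad\text{for large }y,
\end{equation}
where the exponent $C_k$ does not depend on $\zeta$.

\begin{proposition}\label{prop inj}
Let $W$ solve $\cL W=0$ with smooth data supported in $|y|<R$, and let $k\neq0$. If the modes $\pm k$ of $f_+$ and $f_-$ vanish, then $W_k=0$.
\end{proposition}

\begin{proof}
\step{Step 1. The mode stays in $|y|\le R$.}
The bounds in the proof of Lemma \ref{lem tempered} hold on the whole cylinder. In the proof of Lemma \ref{lem linear}, $A$ enters only through the weight and the data at time $t_1=2A+C$. So each of its constants grows at most exponentially in $A$. Taking $A=\max(t-y,0)$, we get
\[
|W_k(t,y)|\le Ce^{C(t-y)}y^{-C_k-1},\qquad y\ge1.
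\]
For $t\le t_1$ this is trivial, because then $y\lesssim1+A$ on the support.

The Laplace transform $\widehat W(\zeta,y)$ of $W_k$ solves \eqref{ODE} with $g=W_k(0)$. For large $\re\zeta$ it satisfies $|e^{\zeta y}\widehat W|\lesssim y^{-C_k-1}$. By \eqref{lower}, it vanishes for $y\ge R$. By reflection it also vanishes for $y\le-R$.

\step{Step 2. The Laplace transform is entire.}
Fix $y\in(-R,R)$. Solving \eqref{ODE} with zero data at $R$ continues $(\hat s,\hat v_2)(\cdot,y)$ holomorphically outside the segment $-ikU([y,R])$. Solving from $-R$ continues it outside $-ikU([-R,y])$. The two continuations agree outside the union of the segments, since that set is connected. As $U$ is monotone, the only possible singularity is $\zeta=-ikU(y)$.

Let $\zeta$ be near this point, with $\re\zeta\ne0$. On one of the intervals $[-R,y]$ and $[y,R]$, the function $|\operatorname{Im}d|$ increases away from $y$. On that interval,
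\[
|d(y')|\gtrsim|d(y'')|+|y'-y''|\quad\text{for }y''\text{ between }y'\text{ and }y.
\]
Integrate \eqref{ODE} from the endpoint $\pm R$ of this interval. The second equation gives $|\hat v_2(y'')|\lesssim1+\sup|\hat s|$, with the supremum taken between the endpoint and $y''$. The first equation and Gronwall's inequality then bound $\hat s$ and $\hat v_2$ uniformly. So the singularity is removable.

\step{Step 3. Conclusion.}
For large $|\zeta|$, \eqref{ODEw} gives $|\hat w|\lesssim e^{2R|\re\zeta|}$. By the Paley--Wiener--Schwartz theorem, the $k$-th modes of $s$ and $v_2$ vanish for $t>2R$. By \eqref{char}, so does that of $v_1$. Backward uniqueness gives $W_k=0$.
\end{proof}

\section{Shock formation in the wave zone}\label{sec5}

In this section $T=\epsilon^{-2/5}$ and $z'=y-(1+T^{-3/2})t$.

\begin{proposition}\label{prop shock}
Let $\sum\epsilon^jW_j$ be a tempered formal solution with $\mathfrak g_+(A)>0$, and let $R>0$. There are $n,\lambda,K_0$ such that the following holds for $K\ge K_0$, $B>0$ and sufficiently small $\epsilon$. Suppose that smooth data at time $t_1$ satisfy
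\begin{equation}\label{close}
\Big\|e^{\lambda y}\Big(W(t_1)-\sum_{j\le K}\epsilon^jW_j(t_1)\Big)\Big\|_{H^n}\le B\epsilon^{K+1}.
\end{equation}
Then there are $t^\sharp$ and $Y$, with $\epsilon I_+(t^\sharp)\mathfrak g_+(A)=1+O(T^{-1/4})$ and $3t^\sharp+R\le Y\lesssim T$, such that the solution is smooth and $O(T^{-2})$ in the domain of determinacy
\[
\{t_1\le t<t^\sharp,\ z'\ge-A,\ y\le Y-2t\}.
\]
The supremum of $|\nabla s|$ over its time slices is comparable to $(t^\sharp-t)^{-1}$ as $t\uparrow t^\sharp$.
\end{proposition}

\subsection{The approximate solution}

We now define $\theta$ by the nonlinear change of variables
\[
x=\Phi(t,y,\theta)=\theta+\int_{y_1}^y\beta+\varphi(t,y,\theta),\qquad J=\Phi_\theta=1+\varphi_\theta.
\]
In the variables $(t,y,\theta)$, equation \eqref{sym} becomes
\begin{equation}\label{blow}
JG+\mathcal AW_\theta=0,\qquad G=W_t+A_2W_y+U'v_2\be,\qquad\mathcal A=U-\varphi_t+A_1-\Phi_yA_2.
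\end{equation}
We require the surfaces $\theta=\mathrm{const}$ to be characteristic:
\begin{equation}\label{eik}
\varphi_t=H(y,W,\Phi_y),\qquad H(y,W,\mathsf p)=U+v_1-\mathsf pv_2-c\langle\mathsf p\rangle.
\end{equation}
Then, with $\bn=\bn(\Phi_y)$ and $r=r(\Phi_y)$,
\begin{equation}\label{kernel}
\mathcal A=c\langle\Phi_y\rangle(I-\sS(\bn)),\qquad\mathcal Ar=0,\qquad r\cdot G=0.
\end{equation}

Solve \eqref{eik} in formal power series, with $\varphi(t_1)=0$ and with $W$ equal to the given formal solution composed with $\Phi$. This produces series $\sum\epsilon^j\varphi_j$ and $\sum\epsilon^j\widetilde W_j$ satisfying \eqref{blow}--\eqref{kernel}, with $\widetilde W_1=W_1$.

\begin{lemma}\label{lem series}
In $\mathcal Z$, with $\cO=\cO_{j\sigma}$, we have
\[
\widetilde W_j=\cO(t^{\frac{9j}4-\frac32}),\quad\partial_\theta\widetilde W_j=\cO(t^{\frac{9j}4-\frac74}),\quad\varphi_j=\cO(t^{\frac{9j}4+\frac12}),\quad\partial_\theta\varphi_j=\cO(t^{\frac{9j}4+\frac14}),
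\]
and $(\partial_t+\partial_y)\partial_\theta\varphi_j=\cO(t^{\frac{9j}4-\frac34})$. Moreover, $\widetilde W_1=\cO(t^{1/2})$ and $\varphi_1=\cO(t^{5/2})$.
\end{lemma}

\begin{proof}
We use induction on $j$. The bounds for $\widetilde W_1$ are in Lemma \ref{lem linear}. For $j\geq2$, the function $\widetilde W_j-W_j$ is a polynomial in the $\varphi_i$ and the $x$-derivatives of the $W_i$, $i<j$. So $\widetilde W_j$ is $j\sigma$-tempered.

Let $\Pi_0$ be the orthogonal projection onto $r_0^\perp$. By \eqref{Ltheta}, \eqref{blow} and \eqref{kernel}, we have $\cL W=F$ with
\[
r_0\cdot F=r_0\cdot G^0W-r\cdot G,\qquad
\Pi_0F=\Pi_0\Big[U(\sS(\bn)-\sS(\bn_0))W_\theta+G^0W-\frac{UJ}{c\langle\Phi_y\rangle}G\Big].
\]
Both expressions are at least quadratic. Remove the common factor $t^{9j/4}$ from the coefficient of $\epsilon^j$. The induction hypothesis then assigns the sizes $t^{-3/2},t^{-7/4},t^{1/2},t^{1/4}$ to $W,W_\theta,\varphi,\varphi_\theta$.

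Apart from the single factor $J$, the nonlinearities are expansions in $W$ and $\varphi_y/U$, which have negative exponents. So it suffices to inspect the terms of lowest degree. Since $r-r_0=O(U^{-2}\varphi_y)$, we find
\[
r_0\cdot F=\cO(t^{-3}),\qquad\Pi_0F=-\varphi_\theta\Pi_0G^0W+\cO(t^{-7/4}).
\]
The displayed product is $\cO(t^{-5/4})$. Its mean involves only $W_{\ne}$, and is therefore $\cO(t^{-3/2})$. Lemma \ref{lem linear} with $q_1=\frac{9j}4-\frac74$ and $q_2=\frac{9j}4-\frac32$ gives the bounds for $\widetilde W_j$.

With the same convention, \eqref{eik} reads
\begin{equation}\label{eik2}
\varphi_t+\frac\beta U\varphi_y=-(\Gamma-1)Us+v_1-\beta v_2+\mathcal N,
\end{equation}
where $\mathcal N$ consists of terms of the types $U^{-3}\varphi_y^2$, $\varphi_yW$, $UW^2$ and higher. Thus $\mathcal N=\cO(t^{-1})$. The coefficient $\beta/U$ is $1-O(U^{-2})$, and its derivatives are $O(U^{-3})$. Integration along characteristics gives the bounds for $\varphi_j$.
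\end{proof}

Let $W_a$ and $\varphi_a$ be the two series truncated at order $K\geq2$, and let $J_a=1+\partial_\theta\varphi_a$. Fix $\bar\tau$ such that $\epsilon I_+(\bar\tau T)\mathfrak g_+(A)\ge2$ for small $\epsilon$, and restrict to $t\le\bar\tau T$. Then $\epsilon t^{9/4}\lesssim T^{-1/4}$. Lemmas \ref{lem linear} and \ref{lem series} and equation \eqref{eik2} give the following facts, where $\partial'=\partial_t+(1+T^{-3/2})\partial_y$ is the time derivative at fixed $z'$.

\begin{itemize}
\item[(a)] $T^2W_a$ and $\varphi_a$ are $\cO_\sigma(1)$. The terms with $j\ge3$ contribute $o(1)$, so the constants are independent of $K$ once $\epsilon$ is small.
\item[(b)] $\partial_\theta W_a=\epsilon U^{1/2}\partial_\theta f_+\br+O(T^{-9/4})$, and
\[
\partial'J_a=-\Gamma\epsilon|U(t)|^{3/2}\partial_\theta f_+(z',\theta)+O(T^{-5/4}).
\]
\item[(c)] By Taylor's formula in $\epsilon$, the pair $(W_a,\varphi_a)$ satisfies \eqref{blow}--\eqref{kernel} up to errors $\cO_{K\sigma}(T^{C-K/4})$, with $C$ independent of $K$.
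\end{itemize}
Integrating (b) gives $J_a=1-\Gamma\epsilon I_+(t)\partial_\theta f_+(z',\theta)+O(T^{-1/4})$. Consequently,
\begin{equation}\label{J}
J_a\le\tfrac12\quad\Longrightarrow\quad t\approx T,\qquad|\partial_\theta s_a|\approx T^{-2},\qquad-\partial'J_a\approx T^{-1}.
\end{equation}
Let $t_*$ be the first time at which $J_a$ vanishes in $\{z'\ge-A\}$. Then $\epsilon I_+(t_*)\mathfrak g_+(A)=1+O(T^{-1/4})$. Set
\[
L=t_*-t,\qquad t_0=t_*-T^{-1}.
\]
By \eqref{J} and (a), there is a small $c_1>0$ such that
\begin{equation}\label{JL}
J_a\gtrsim L/T\quad\text{for }t<t_*,\ z'\ge-A-c_1L/T.
\end{equation}

\subsection{Stability up to time \texorpdfstring{$t_0$}{t0}}

In this subsection $W_a$ is regarded as a function of $(t,x,y)$, and derivatives are taken in these variables.

\begin{lemma}\label{lem stab}
Let $n\ge4$ and $\lambda=\lambda_0$, and let $K'$ be given. If $K$ is large and \eqref{close} holds, then for small $\epsilon$ the solution exists in $\{t_1\le t\le t_0,\ z'\ge-A\}$. On each time slice, $\|e^{\lambda z}(W-W_a)\|_{H^n}\le T^{-K'}$.
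\end{lemma}

\begin{proof}
Let $\chi$ be a smooth function of $(z'+A)T/L$ that equals $1$ for $z'\ge-A$ and is supported in the region \eqref{JL}. Let $\mathcal R$ be the residual of $W_a$ in \eqref{sym}. We solve on the whole cylinder
\begin{equation}\label{err}
\cL\mathring W+\chi\big[a_j(W_a+\mathring W)\partial_j(W_a+\mathring W)-a_j(W_a)\partial_jW_a\big]=-\chi\mathcal R,
\end{equation}
with data $\chi(W-W_a)$ at time $t_1$. Where $\chi=1$, the sum $W_a+\mathring W$ solves \eqref{sym}. Put $V=e^{\lambda z}\mathring W$. We may take $K'$ large, and we make the bootstrap assumption $\|V\|_{H^n}\le T^{-K'}$.

\step{Step 1. The structure of the equation.}
By the chain rule, (a) and \eqref{JL}, we have on the support of $\chi$
\[
|W_a|\lesssim T^{-2},\qquad|\partial_xW_a|\lesssim\frac1{TL},\qquad\partial_yW_a=\gamma\br+O\Big(\frac1{TL}\Big),\quad|\gamma|\lesssim\frac1L.
\]
For the third bound we used (c), which shows that the component of $\partial_\theta W_a$ orthogonal to $r$ is $O(T^{-2}/U)$, together with $r=\br+O(1/U)$.

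Equation \eqref{err} takes the form
\[
\cL_\lambda V+\partial_j(\tilde a_jV)+\mathcal BV=-e^{\lambda z}\chi\mathcal R,\qquad\tilde a_j=\chi a_j(W_a+\mathring W).
\]
Since $|\partial_y\chi|\lesssim T/L$ and $T^{-1}\le L\lesssim T$, we have
\[
\mathcal B\xi=\chi\gamma\big[(a_2'(0)\xi)\br-(a_2'(0)\br)\xi\big]+O\Big(\frac{|\xi|}{TL}\Big),\qquad a_2'(0)\xi=\xi_2I+(\Gamma-1)\xi_0\sS(e_2).
\]
The bracket vanishes for $\xi=\br$. It equals $-\be$, which is orthogonal to $\br$, for $\xi=\be$. So \eqref{coef} holds with $C_0$ independent of $K$.

\step{Step 2. Higher derivatives.}
Let $\partial^\alpha$ be a product of $|\alpha|\le n$ factors $\partial_y$ and $T\partial_x$. Then $\partial^\alpha V$ solves the same equation, with additional sources of four kinds:
\begin{itemize}
\item $T^{-1}U'\partial^{\alpha'}V$ with $|\alpha'|=|\alpha|$;
\item $\partial_j(b\,\partial^{\alpha'}V)$ with $|\alpha'|=|\alpha|-1$, where $|b|\lesssim1/L$ and $|\nabla b|\le T^C$;
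\item $O(T^C)\partial^{\alpha'}V$ with $|\alpha'|<|\alpha|$;
\item terms at least quadratic in $\mathring W$, with $L^2$ norm at most $T^C\|V\|_{H^n}^2$.
\end{itemize}
Here and below the exponent $C$ depends on $n$ but not on $K$. Multiplication by $U'$ is bounded in the norm $\|m\cdot\|$, and $\|m\nabla g\|\lesssim\|\nabla g\|+L\|\partial_xg\|$. So the first two kinds are bounded in that norm by
\[
\frac CL\sum_{|\alpha'|=|\alpha|}\|m\partial^{\alpha'}V\|+T^C\sum_{|\alpha'|<|\alpha|}\|\partial^{\alpha'}V\|.
\]
Since $\int_{t_1}^{t_0}dt/L\lesssim\log T$, Proposition \ref{prop energy} and induction on $|\alpha|$ give
\[
\|V\|_{H^n}\le T^C\big(T^{-K/4}+T^{-2K'}\big).
\]
We used (c), \eqref{close} and $K\sigma>\lambda$ for the residual and the data. Taking first $K'$ and then $K$ large closes the bootstrap.
\end{proof}

\subsection{The last time interval}

\begin{proof}[Proof of Proposition \ref{prop shock}]
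Choose $R_1\ge R+1$ such that $J_a>\frac12$ for $z'\ge R_1-1-T^{-3/2}t_*$, and put $Y=3t_*+R_1$. We work in
\[
t_0\le t\le t_0+2T^{-1},\qquad z'\ge-A,\qquad y\le Y-2t.
\]
In this region $z$ is bounded and $U\approx T$. Let $\varphi$ solve the exact equation \eqref{eik} with $\varphi(t_0)=\varphi_a(t_0)$. From now on all derivatives are taken in $(t,y,\theta)$. Set $X=(T^2W,\varphi)$ and $X_a=(T^2W_a,\varphi_a)$.

Let $N$ be an even integer, to be fixed in Step 4, and let $n=N+2$. At time $t_0$ we have $J\gtrsim T^{-2}$, and time derivatives are determined by \eqref{blow} and \eqref{eik}. By Lemma \ref{lem stab} and (c), we can choose $K_0$ so that
\begin{equation}\label{init}
|\partial^\alpha(X-X_a)|\le T^{-10}\quad\text{at }t=t_0,\qquad|\alpha|\le N.
\end{equation}

\step{Step 1. The bootstrap.}
Let $t^\sharp\le t_0+2T^{-1}$ be maximal such that, for $t<t^\sharp$, the pair $X$ exists and is smooth, $J>0$, and
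\begin{equation}\label{boot}
|\partial^\alpha(X-X_a)|\le T^{-4},\qquad|\alpha|\le N/2+2.
\end{equation}
Below, $C_0$ and $c_0$ denote positive constants independent of $N$ and $K$. By \eqref{J} and \eqref{boot},
\begin{equation}\label{Jmin}
J\ge c_0(t^\sharp-t)/T,\qquad|W_\theta|\le C_0T^{-2}.
\end{equation}
For $1\le|\alpha|\le N$ define the good unknowns
\[
\psi_\alpha=J^{-1}\partial^\alpha\varphi,\qquad\dot W_\alpha=\partial^\alpha W-\psi_\alpha W_\theta,\qquad\Sigma^2=T^{-4}+\sum_\alpha\big(|\dot W_\alpha|^2+T^{-4}\psi_\alpha^2\big).
\]
Then $|\partial^\alpha W|\le C_N\Sigma$ and $|\partial^\alpha\varphi|\le JT^2\Sigma$. In a differentiated product, all factors but one are controlled by \eqref{boot}. We drop the index $\alpha$.

\step{Step 2. Equations for the good unknowns.}
Let $\mathcal D=\partial_t+A_2\partial_y$ and $\mathcal P=J\mathcal D+\mathcal A\partial_\theta$. For a scalar $\phi$, $\mathcal D\phi$ denotes the matrix $\phi_t+\phi_yA_2$. Although $\mathcal A$ has size $T$, its derivatives of low order are bounded. Applying $\partial^\alpha$ to \eqref{blow} therefore gives
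\[
\mathcal P\partial^\alpha W+(J\psi)_\theta G-\mathcal D(J\psi)W_\theta=O(C_N\Sigma).
\]
Using $\mathcal AW_\theta=-JG$, we compute
\[
(J\psi)_\theta G-\mathcal D(J\psi)W_\theta=-\mathcal P(\psi W_\theta)+\psi\big[\mathcal PW_\theta+J_\theta G-(\mathcal DJ)W_\theta\big].
\]
The bracket is $O(T^{-2})$, by the $\theta$-derivative of \eqref{blow}. Hence
\begin{equation}\label{g1}
|\mathcal P\dot W|\le C_N\Sigma.
\end{equation}

Let $\mathcal T=\partial_t-H_{\mathsf p}\partial_y$. From \eqref{eik} we get $\mathcal TJ=H_W\cdot W_\theta$ and
\[
\mathcal T\partial^\alpha\varphi=H_W\cdot\partial^\alpha W+O\big(C_N(JT^2+1)\Sigma\big).
\]
Here we used $H(y,0,\beta)=0$ and the fact that the low-order derivatives of $H_W$ are bounded. Since $|H_W|\le C_0T$, it follows that
\begin{equation}\label{g2}
|J\mathcal T\psi|\le C_0T|\dot W|+C_N(JT^2+1)\Sigma.
\end{equation}

The $r$-component of \eqref{g1} satisfies a better bound. Differentiating $(U+A_1-\mathsf pA_2-H)r(\mathsf p)=0$ in $\mathsf p$ gives $\mathcal Ar'=(A_2+H_{\mathsf p})r$. Hence $r\cdot A_2W_\theta=-H_{\mathsf p}\,r\cdot W_\theta-Jr'\cdot G$, and
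\[
r\cdot\mathcal D(\psi W_\theta)=(\mathcal T\psi)\,r\cdot W_\theta-J\psi_y\,r'\cdot G+O(C_N\Sigma).
\]
On the other hand, applying $\partial^\alpha$ to $r\cdot G=0$ gives
\[
r\cdot\mathcal D\partial^\alpha W=-(J\psi)_y\,r'\cdot G+O(C_N\Sigma).
\]
The terms with $\psi_y\,r'\cdot G$ cancel on subtraction. Since $r\cdot\mathcal P=Jr\cdot\mathcal D$, the bounds \eqref{Jmin} and \eqref{g2} yield
\begin{equation}\label{g3}
|r\cdot\mathcal P\dot W|\le C_0T^{-1}|\dot W|+C_N(J+T^{-2})\Sigma.
\end{equation}

\step{Step 3. The top-order energy.}
Let $\Pi$ be the orthogonal projection onto $r^\perp$. With a constant $\kappa=\kappa(N)$ chosen below, set
\[
E=T^{-4}+\sum_\alpha\int e^{\kappa\varphi}J\big(|\dot W|^2+T^{-4}\psi^2\big)\,dy\,d\theta.
\]
Multiply $\mathcal P\dot W$ by $2e^{\kappa\varphi}\dot W$ and $J\mathcal T\psi$ by $2T^{-4}e^{\kappa\varphi}\psi$, and integrate. The boundary fluxes have the good sign, because $-H_{\mathsf p}$ and the eigenvalues of $A_2$ lie in $(-2,1+T^{-3/2})$. The derivatives of the coefficients are
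\[
J_t+(JA_2)_y+\mathcal A_\theta=J\partial_yA_2+(A_1'W_\theta-\Phi_yA_2'W_\theta),\qquad\mathcal TJ-J\partial_yH_{\mathsf p}.
\]
They are bounded by $C_0T^{-1}+C_NJ$. Since $\varphi_\theta=J-1$, the weight contributes at most
\[
-\kappa\,\dot W\cdot\mathcal A\dot W+C_N\kappa TJ\Sigma^2\le-c_0\kappa T|\Pi\dot W|^2+C_N\kappa TJ\Sigma^2.
\]
The contribution of \eqref{g1} orthogonal to $r$ satisfies
\[
C_N|\Pi\dot W|\Sigma\le c_0\kappa T|\Pi\dot W|^2+\frac{C_N^2}{c_0\kappa T}\Sigma^2.
\]
Choose $\kappa$ so large that the last terms sum to at most $T^{-1}\Sigma^2$. In \eqref{g2} and \eqref{g3}, the terms with the constant $C_0$ involve only the same index $\alpha$. So for small $\epsilon$,
\[
E'\le\int e^{\kappa\varphi}\big(C_0T^{-1}+C_NTJ\big)\Sigma^2\,dy\,d\theta\le\Big(\frac{\kappa_0}{t^\sharp-t}+C_NT\Big)E,
\]
where, by \eqref{Jmin}, $\kappa_0$ \emph{does not depend on $N$}. We have $E(t_0)\le C_NT^{-2}$ and $t^\sharp-t_0\le2T^{-1}$. Therefore
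\begin{equation}\label{top}
\|\partial^\alpha X(t)\|\le C_NT^2\big(T(t^\sharp-t)\big)^{-(\kappa_0+1)/2},\qquad|\alpha|\le N.
\end{equation}

\step{Step 4. Descent and conclusion.}
Let $j=\lceil\kappa_0\rceil+10$ and $N=2j+8$. For $|\alpha|\le N-j$, apply Taylor's formula of order $j$ to $\partial^\alpha(X-X_a)$ along the lines of $\partial'$. By \eqref{init} and \eqref{top},
\[
\|\partial^\alpha(X-X_a)(t)\|\lesssim T^{-10}+\int_{t_0}^t(t-t')^{j-1}T^2\big(T(t^\sharp-t')\big)^{-(\kappa_0+1)/2}dt'\lesssim T^{-8}.
\]
Since $N-j-2=N/2+2$, Sobolev embedding improves \eqref{boot}.

By \eqref{J}, at time $t_0+2T^{-1}$ the function $J_a$ takes a value below $-c_0T^{-2}$ in our region. Thus $t^\sharp<t_0+2T^{-1}$. If $J$ stayed bounded below up to $t^\sharp$, then $W$ would be bounded in $C^1$ in the physical variables and would continue smoothly. So would the solution $\varphi$ of the first-order equation \eqref{eik}, since it is bounded in $C^2$. This contradicts the maximality of $t^\sharp$.

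Hence $J$ vanishes at some point at time $t^\sharp$, and \eqref{J} gives $\min J\approx(t^\sharp-t)/T$. Near that point, the physical derivative $s_y-\Phi_yJ^{-1}s_\theta$ has size $(TJ)^{-1}\approx(t^\sharp-t)^{-1}$. The matching upper bound follows from \eqref{Jmin}.
\end{proof}

\section{The global estimate for slowly varying shear}\label{sec6}

In this section $\|U''\|_{W^{n,\infty}}\le\delta_0$, and $T\ge1$ is a free parameter. We put $\delta=\epsilon T^{1/2}$ and let $Z$ range over $\partial_t$, $\partial_x$ and $T^{-1}\partial_y$.

\begin{proposition}\label{prop global}
If $\delta_0$ is small, there is $c_1>0$, depending on the data, with the following property. If $T^2\delta\le c_1$, the solution exists on $[0,T]$ and satisfies $\|(\rho-1,v)\|_{L^2\cap L^\infty}\lesssim\delta$.
\end{proposition}

\subsection{The weights}

Let $\Lambda=(k^2+\eta^2)^{1/2}$, $\vs=|k|/\Lambda$ and $\mathsf h=U'k\eta\Lambda^{-2}$. With a large constant $\kappa$, define
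\[
\Psi(\xi)=\frac1{1+\xi^2/T^2}\int_0^\xi\langle\xi'\rangle^{-3/2}d\xi',\qquad\nu=e^{\kappa\Psi(\eta/k)},\qquad\mu=\nu\,(T^{-2}+\vs^2)^{1/4},
\]
where $\nu=1$ for $k=0$. Then $\nu\approx1$ and $\Psi'(\eta/k)=\vs^{3/2}+O(1/T)$. As in \eqref{Dm},
\begin{equation}\label{Dmu}
[D,\nu]\nu^{-1}=-\kappa U'\vs^{3/2}+\mathcal R,\qquad[D,\mu]\mu^{-1}=\tfrac12\mathsf h-\kappa U'\vs^{3/2}+\mathcal R,
\end{equation}
where $\mathcal R$ stands for operators $O(C_\kappa/T)+O(C_\kappa\delta_0\vs^2)$.

\begin{lemma}\label{lem comm}
There is an absolute integer $n_0$ such that, for $\mathfrak m\in\{\mu,\nu\}$,
\[
\|\nabla[\mathfrak m,b]g\|\le C_\kappa T\max_{i+j\le n_0}\|\partial_x^i(T^{-1}\partial_y)^jb\|_\infty\|\mathfrak mg\|.
\]
\end{lemma}

\begin{proof}
By Fourier expansion in $x$, it suffices to treat $e^{ilx}b(y)$ with a polynomial loss in $l$. On the mode $k$,
\[
[\mathfrak m,e^{ilx}b]g=e^{ilx}\big((\mathfrak m_{k+l}-\mathfrak m_k)(bg)+[\mathfrak m_k,b]g\big).
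\]
Regarding $k$ as a real variable, direct differentiation gives $\Lambda|\partial_k\mathfrak m|\lesssim T\inf\mathfrak m$. This bounds the first term at frequencies where $\Lambda\ge2|l|$. At the other frequencies we use $\sup\mathfrak m\lesssim T\inf\mathfrak m$.

For the second term, let $\Lambda_T=(T^2+\Lambda^2)^{1/2}$. Let $\mathfrak m^T\lesssim\mathfrak m$ be $1$ if $\mathfrak m=\nu$, and $(T^{-2}+k^2\Lambda_T^{-2})^{1/4}$ if $\mathfrak m=\mu$. Split $\mathfrak m=\mathfrak m_{lo}+\mathfrak m_{hi}$ by a smooth cutoff at $\Lambda\approx T$. In the variable $Ty$, \eqref{calc} shows that $b$ is bounded in the norm $\|\mathfrak m^T\cdot\|$ and that
\[
\|\Lambda_T[\mathfrak m_{hi},b]g\|\lesssim T\|\mathfrak m^Tg\|.
\]
Finally, $(1+\Lambda)\mathfrak m_{lo}\lesssim T\mathfrak m^T$. So the two terms of $[\mathfrak m_{lo},b]$ can be estimated separately.
\end{proof}

\subsection{The energy estimate}

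We now use the unknown $W=(\varrho,v)$, where $\varrho=\rho-1$, and put $\omega=\partial_xv_2-\partial_yv_1$. Let $\mathcal H=\frac12\rho|v|^2+\mathsf e(\rho)$, where $\mathsf e''=p'/\rho$ and $\mathsf e(1)=\mathsf e'(1)=0$. With $\mathcal N(W)=\nabla_W\mathcal H-W=O(|W|^2)$, the equations are
\begin{equation}\label{Ham}
\cL W+\sS(\nabla)\mathcal N(W)=(0,\omega v_2,-\omega v_1).
\end{equation}
The perturbation $\mathfrak q=(\omega+U'\varrho)/\rho$ of the potential vorticity satisfies $(D+v\cdot\nabla)\mathfrak q=U''v_2$. Following \cite{LZZ}, we correct it:
\[
\Theta=\mathfrak q-U''h,\qquad h_{\ne}=-\partial_y\Delta^{-1}\varrho_{\ne},\qquad\bar h=\int_0^t\overline{\rho v_2}\,dt'.
\]
Then $\partial_y\bar h=\bar\varrho(0)-\bar\varrho$, and
\begin{equation}\label{Theta}
\begin{gathered}
(D+v\cdot\nabla)\Theta=U''\mathcal G-v\cdot\nabla(U''h),\\
\mathcal G:=v_2-Dh=\mathcal G_0-\partial_y\Delta^{-1}\nabla\cdot(\varrho v),\qquad\mathcal G_0=\partial_x\Delta^{-1}\omega+[U\partial_x,\partial_y\Delta^{-1}]\varrho.
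\end{gathered}
\end{equation}
Both operators in $\mathcal G_0$ are $O(|k|\Lambda^{-2})$.

\begin{proof}[Proof of Proposition \ref{prop global}]
Fix $N=2n_0+20$, and make the bootstrap assumption
\[
\mathcal M:=\sum_{|\alpha|\le N}\big(\|\mu Z^\alpha W\|+\|Z^\alpha\Theta\|+T^{-1/2}\|Z^\alpha\bar h\|\big)\le B\epsilon.
\]
Initially $\mathcal M\le C\epsilon$. Constants that may depend on $B$ are written $C_B$, and $c_1$ will be small in terms of $B$. We call a function \emph{negligible} if its $L^2$ norm is at most $C_BT\delta\epsilon+C_\kappa T^{-1}\mathcal M$. Note that $T\delta\epsilon=T^{1/2}\delta^2$. Put
\[
\mathrm{Err}=C_BT\delta\epsilon^2+C_\kappa T^{-1}\mathcal M^2.
\]

\step{Step 1. Pointwise bounds.}
For $|\alpha|\le N$ we have
\[
\|Z^\alpha(W,h,\nabla h,\mathfrak q,\omega)\|\le C_B\delta,\qquad\|Z^\alpha\mathcal G\|\le C_B\epsilon.
\]
Sobolev embedding in terms of $Z$ loses a factor $T^{1/2}$. So for $|\alpha|\le N-2$, the first group is $O(C_BT^{1/2}\delta)$ pointwise, and $|Z^\alpha\Theta|\le C_B\delta$.

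For $W$ there is no loss. Put $w_\pm=(\varrho\pm v_2)/2$. By \eqref{Ham}, \eqref{char} and $\partial_yv_1=\partial_xv_2-\omega$,
\[
\|(\partial_y\pm U\partial_x)Z^\alpha w_\pm\|+\|\partial_yZ^\alpha v_1\|\le C_B\delta,\qquad|\alpha|\le N-1.
\]
The operator $U\partial_x$ is skew on each circle $y=\mathrm{const}$, so $\sup_y\|Z^\alpha W\|_{L^2_x}\le C_B\delta$. Therefore
\begin{equation}\label{Linf}
|Z^\alpha W|\le C_B\delta,\qquad|\alpha|\le N-2.
\end{equation}

\step{Step 2. The modified vorticity.}
Apply $Z^\alpha$ to \eqref{Theta}. The only terms of $[Z^\alpha,D+v\cdot\nabla]\Theta$ that are not negligible are $Z^\gamma v_2\,\partial_yZ^{\alpha-\gamma}\Theta$ with $|\gamma|>N/2$. Since $v_2=Dh+\mathcal G$, we remove them by setting
\[
\Theta_\alpha=Z^\alpha\Theta+\sum_{\gamma\le\alpha,\ |\gamma|>N/2}\binom\alpha\gamma Z^\gamma h\,\partial_yZ^{\alpha-\gamma}\Theta,\qquad\|\Theta_\alpha-Z^\alpha\Theta\|\le C_BT\delta^2.
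\]
For these $\gamma$, Step 1 and \eqref{Theta} give
\begin{gather*}
\|(D+v\cdot\nabla)Z^\gamma h-Z^\gamma v_2\|\le C_B\epsilon,\\
|\partial_yZ^{\alpha-\gamma}\Theta|\le C_BT\delta,\qquad|(D+v\cdot\nabla)\partial_yZ^{\alpha-\gamma}\Theta|\le C_BT^{1/2}\delta.
\end{gather*}
Hence $(D+v\cdot\nabla)\Theta_\alpha-Z^\alpha(U''\mathcal G_0)$ is negligible.

Define
\[
\mathsf r_\alpha=\mu Z^\alpha\varrho,\qquad\mathsf a_\alpha=\mu\Lambda^{-1}\nabla\cdot Z^\alpha v,\qquad\mathfrak D_\alpha=\|\vs^{3/4}(\mathsf r_\alpha,\mathsf a_\alpha,\nu\Theta_\alpha)\|^2,\qquad\mathfrak D=\sum_\alpha\mathfrak D_\alpha.
\]
From $\omega=\rho(\Theta+U''h)-U'\varrho$ and \eqref{calc}, we get
\begin{equation}\label{omega}
\|\vs^{3/4}\mu Z^\alpha\omega\|^2\le C\mathfrak D_\alpha+C_\kappa\delta_0\mathfrak D+\mathrm{Err},
\end{equation}
with $C$ independent of $\kappa$. We used that $(T\delta^2)^2\le T\delta\epsilon^2$.

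Note that $|k|\Lambda^{-2}\le C_\kappa\vs^{3/2}\mu$. The transport term $v\cdot\nabla$ is controlled by Lemma \ref{lem comm} and \eqref{Linf}. Thus \eqref{Dmu} and \eqref{omega} give
\begin{equation}\label{ETheta}
\frac d{dt}\|\nu\Theta_\alpha\|^2+\kappa U'_{\inf}\|\vs^{3/4}\nu\Theta_\alpha\|^2\le C_\kappa\delta_0\mathfrak D+\mathrm{Err}.
\end{equation}

\step{Step 3. The acoustic energy.}
Let $b=\mathcal N'(W)$, a symmetric matrix, and let $g=\mu Z^\alpha W$. The difference $Z^\alpha\mathcal N-bZ^\alpha W$ and its first $Z$-derivatives have norm at most $C_B\delta^2$. Moreover, $\mu\Lambda\lesssim T^{1/2}(|k|+|\eta|/T)$. By \eqref{Ham}, \eqref{Linf} and Lemma \ref{lem comm},
\[
\mu\cL Z^\alpha W+\sS(\nabla)(bg)\quad\text{is negligible.}
\]
The term $\sS(\nabla)(bg)$ has no solenoidal part. So it contributes $-2\langle\sS(\nabla)(bg),g\rangle$ to the derivative of $\|\mathsf r_\alpha\|^2+\|\mathsf a_\alpha\|^2$. Since $\sS(\nabla)$ is skew and $|Db|\le C_BT\delta$, this is cancelled by $\frac d{dt}\langle bg,g\rangle$, up to $\mathrm{Err}$.

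It remains to compute the linear terms. For $\cL W=0$ we have
\[
D\varrho+\nabla\cdot v=0,\qquad D\nabla\cdot v+\Delta\varrho=-2U'\partial_xv_2,\qquad\partial_xv_2=k\eta\Lambda^{-2}\nabla\cdot v+\vs^2\omega.
\]
Also $[D,\Lambda^{-1}]\Lambda=\mathsf h+O(\delta_0\vs^2)$. Up to remainders of the type $\mathcal R$ in \eqref{Dmu}, the linear terms are therefore
\begin{align*}
D\mathsf r_\alpha+\Lambda\mathsf a_\alpha&=\big(\tfrac12\mathsf h-\kappa U'\vs^{3/2}\big)\mathsf r_\alpha,\\
D\mathsf a_\alpha-\Lambda\mathsf r_\alpha&=\big(-\tfrac12\mathsf h-\kappa U'\vs^{3/2}\big)\mathsf a_\alpha-2U'\vs^2\Lambda^{-1}\mu Z^\alpha\omega.
\end{align*}
For $k=0$ the right-hand sides vanish. Put $\mathsf c=\mathsf h(\Lambda+\Lambda_0)^{-1}$, with a large constant $\Lambda_0$, and
\[
E_\alpha=\|\mathsf r_\alpha\|^2+\|\mathsf a_\alpha\|^2-\langle\mathsf c\,\mathsf r_\alpha,\mathsf a_\alpha\rangle+\langle bg,g\rangle.
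\]
We have $\mathsf c\Lambda=\mathsf h+O(\Lambda_0\vs^2)$. So the derivative of the cross term cancels $\langle\mathsf h\mathsf r_\alpha,\mathsf r_\alpha\rangle-\langle\mathsf h\mathsf a_\alpha,\mathsf a_\alpha\rangle$, up to $C\mathfrak D_\alpha$. Its terms containing $\kappa$ carry a factor $\Lambda_0^{-1}$ and are absorbed by the dissipation. Its nonlinear terms are part of $\mathrm{Err}$, because $\mathsf c=O(\Lambda^{-1})$. With \eqref{omega}, we obtain
\begin{equation}\label{Eac}
\frac d{dt}E_\alpha+\kappa U'_{\inf}\|\vs^{3/4}(\mathsf r_\alpha,\mathsf a_\alpha)\|^2\le C\mathfrak D_\alpha+C_\kappa\delta_0\mathfrak D+\mathrm{Err},
\end{equation}
where $C$ is independent of $\kappa$.

Let $\mathcal E=\epsilon^2+\sum_\alpha(E_\alpha+\|\nu\Theta_\alpha\|^2)$. Choose $\kappa$ large and then $\delta_0$ small, in terms of $U'_{\inf}$ and $U'_{\sup}$ only. Adding \eqref{ETheta} and \eqref{Eac} gives $\mathcal E'\le\mathrm{Err}$.

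\step{Step 4. Closing the estimate.}
We claim that
\begin{equation}\label{coer}
\mathcal M\le C\mathcal E^{1/2}+C_BT^2\delta\epsilon.
\end{equation}
The energy controls $\Theta$ and the acoustic components. It also controls the solenoidal part of $v_{\ne}$, through the formula for $\omega$. Only $\bar h$ and $\bar v_1$ remain.

If $Z^\alpha$ contains $\partial_t$ or $T^{-1}\partial_y$, then $Z^\alpha\bar h$ is expressed through $\overline{\rho v_2}$ or $\bar\varrho(0)-\bar\varrho$. For $\bar h$ itself, the averaged momentum equation gives
\[
(\partial_t^2-\partial_y^2)\bar h=-\partial_y\bar\varrho(0)-\partial_y\overline{\rho v_2^2+p(\rho)-p(1)-\varrho}.
\]
The data are $O(\epsilon)$ in $L^1$, so d'Alembert's formula gives $\|\bar h\|\le C\delta+C_BT\delta^2$. Finally,
\[
\bar v_1=\bar v_1(0)-U'\bar h+\int_0^t\big(U'\overline{\varrho v_2}+\overline{\omega v_2}\big)\,dt',
\]
and the $Z$-derivatives of the integral have norm at most $C_BT^{3/2}\delta^2$. This proves \eqref{coer}.

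Gronwall's inequality on $[0,T]$ now gives $\mathcal M^2\le(C+C_Bc_1)\epsilon^2$. Choosing $B$ large and then $c_1$ small closes the bootstrap. The bound \eqref{Linf} allows the solution to be continued, and gives the stated estimate.
\end{proof}

\section{Proof of the main theorems}\label{sec7}

\begin{proof}[Proof of Theorem \ref{thm1}]
Part (i) follows from Proposition \ref{prop inj}. For (ii), by reflection it suffices to treat the sign $+$. On the fixed interval $[0,t_1]$, the solution exists for small $\epsilon$, depends smoothly on $\epsilon$, and is supported in $|y|\le t+R$. So \eqref{close} holds for every $K$. By Lemma \ref{lem tempered}, Proposition \ref{prop shock} applies. Above the line $y=Y-2t$ the perturbation vanishes, because $Y\ge3t^\sharp+R$. Since $T^{-2}=\epsilon^{4/5}$ and $T^{-3/2}=\epsilon^{3/5}$, this proves (ii).

The zone $\Omega$ is a domain of determinacy, so a smooth solution on the whole cylinder coincides there with the one just constructed. Hence $T_\epsilon\le t^\sharp$. By (i), one of the numbers $\mathfrak g_\pm(A)$ is positive for some $A$, and (iii) follows.
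\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Apply Proposition \ref{prop global} with $T=\max(1,t)$. The last assertion then follows from Theorem \ref{thm1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $e^{\zeta t+ikx}\widehat W$ be the chosen mode, with $\zeta=\sigma+i\tau$. By \eqref{ODEw}, there are no unstable modes with $k=0$. So $k\ne0$.

\step{Step 1. Solving the ordinary differential equation.}
Fix any integer $k'$ and any $\zeta'$ with $\sigma'=\re\zeta'>0$. Let $\mathcal X_{\sigma'}$ be the class of functions each derivative of which is $O(\langle y\rangle^Ce^{-\sigma'|y|})$ for some $C$.

The diagonal part of \eqref{ODEw} has a Green's function bounded by $e^{-\sigma'|y-y'|}$. The coupling is $O(\langle y\rangle^{-1})$, so its composition with the Green's function is Hilbert--Schmidt. By the Fredholm alternative, \eqref{ODEw} has an $L^2$ solution for every $g\in\mathcal X_{\sigma'}$, unless $(k',\zeta')$ carries an unstable mode.

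Every such $L^2$ solution belongs to $\mathcal X_{\sigma'}$. Indeed, it is bounded. On $\pm y\ge y_2$, the integral equation for bounded solutions is a contraction both in $L^\infty$ and in $|y|^Ce^{-\sigma'|y|}L^\infty$, if first $C$ and then $y_2$ are large. Derivatives are estimated from the equation.

\step{Step 2. The formal solution.}
Let $W_1=\re(e^{\zeta t+ikx}\widehat W)$. No mode has growth rate $j\sigma$ with $j\ge2$. So Step 1 yields, recursively, a formal solution with
\[
W_j=e^{j\sigma t}\sum_{|l|\le j}e^{il(kx+\tau t)}W_{jl}(y),\qquad W_{jl}\in\mathcal X_{j\sigma}.
\]
It is tempered. If its field $f_+$ vanished, Lemma \ref{lem linear} would make $e^{\zeta y}\widehat W$ decay faster than any power of $y$. By \eqref{lower} and uniqueness for \eqref{ODE}, this would force $\widehat W=0$. So we can fix $A$ with $\mathfrak g_+(A)>0$. Take $n,\lambda,K_0$ from Proposition \ref{prop shock}.

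\step{Step 3. Leaving the unstable mode.}
Put $W^K=\sum_{j\le K}W_j$ and $S=\sigma^{-1}\log(1/\epsilon)$. Let $W$ be the solution with $W(-S)=W^K(-S)$. These data are $O(\epsilon)$ in every Sobolev space. Let
\[
\mathcal Y=\|\cosh(\lambda y)(W-W^K)\|_{H^n}.
\]
If $K\sigma>\lambda$, the standard energy estimate gives
\[
\mathcal Y'\le C_1\mathcal Y+C_Ke^{(K+1)\sigma t}
\]
for $t\le-C_K$, as long as $\mathcal Y$ is small. The constant $C_1$ is independent of $K$ and $S$. Choose $K\ge K_0$ with $K\sigma>C_1+\lambda$. Then, with $B$ independent of $S$,
\[
\mathcal Y\le Be^{(K+1)\sigma t},\qquad-S\le t\le-B.
\]

For $t_2=\sigma^{-1}\log\epsilon_0$ we have
\[
W_j(t+t_2,x-\tau t_2/k,y)=\epsilon_0^jW_j(t,x,y).
\]
So the corresponding translate of $W$ satisfies \eqref{close} with the parameter $\epsilon_0$, and with a constant independent of $\epsilon_0$ and $S$. Fix $\epsilon_0$ small enough for Proposition \ref{prop shock} to apply. For all large $S$, a shock then forms in a bounded region of spacetime that does not depend on $S$. This happens at most $S+C$ after the initial time.

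Finally, cut off the data smoothly for $|y|\ge3S$. By finite speed of propagation, this does not change the solution in the domain of determinacy of the shock.
\end{proof}

\begin{remark}\label{rem example}
Let $U_\delta=b\tanh(y/\delta)+\delta y$ with $0<b<\sqrt2$. The system \eqref{ODE} for $(\hat s,\hat v_2/d)$ involves $U$ but not $U'$. As $\delta\to0$, its coefficients converge in $L^1_{loc}$ to those of the vortex sheet $b\operatorname{sgn}y$, which has an unstable mode by the classical Kelvin--Helmholtz computation; see \cite{WWWZ}. On $|y|\ge1$ we have $U_\delta'\to0$ uniformly, and
\[
\frac d{dy}\re(\hat s\,\overline{\hat v_2})=-\re\zeta\,|\widehat W|^2-U_\delta'\re(\hat v_2\overline{\hat v_1}).
\]
So the decaying solutions on the two half-lines, normalized by $\hat w_\pm(\pm1)=1$, are uniformly bounded in $L^2$ and converge to those of the vortex sheet. Their Wronskian is holomorphic in $\zeta$. By Hurwitz's theorem, $U_\delta$ has an unstable mode for small $\delta$.
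\end{remark}

\end{document}
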